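# The image of the Debarre–Voisin period map and Hilbert squares of K3 surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Meng proved that the Hilbert square of a general K3 surface of genus 16 is canonically a Debarre–Voisin fourfold. We remove the word "general" and determine exactly the surfaces for which this holds. They include every surface of Picard rank one. We construct analogous models in all genera $m^2+m+4$, $m\ge3$. The main step is to determine the image of the period map of smooth Debarre–Voisin fourfolds: it is the complement of six Heegner divisors.

## 1. Introduction

We work over $\mathbb C$. Let $V$ be a vector space of dimension 10. A trivector $\sigma\in\wedge^3V^\vee$ defines the scheme
$$X_\sigma=\{[U]\in \mathrm{Gr}(6,V):\sigma|_U=0\}.$$
If $X_\sigma$ is smooth of dimension 4, it is hyperkähler of $K3^{[2]}$-type. Its Plücker class has square 22 and divisibility 2 for the Beauville–Bogomolov form $q$ [DV]. We say that a pair $(X,H)$ *is Debarre–Voisin* if it is isomorphic to such a smooth $(X_\sigma,\mathcal O(1))$. Let $\mathcal P$ be the period space of these polarized fourfolds, and let $\mathcal D_{2e}\subset\mathcal P$ be the Heegner divisor of discriminant $2e$.

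### Previous results

The period map from the GIT moduli space of trivectors to $\mathcal P$ is birational (O'Grady [OG]). It is an open immersion on the locus of smooth fourfolds (Song [So]).

A divisor of $\mathcal P$ is called *HLS* if it corresponds to no divisor of the GIT quotient. Debarre, Han, O'Grady and Voisin [DHOV] showed that $\mathcal D_2,\mathcal D_6,\mathcal D_{10},\mathcal D_{18}$ are HLS. Oberdieck [Ob] added $\mathcal D_8$, and Song [So] showed that no other Heegner divisor is HLS. These results do not determine the image of the period map. For example, they leave open whether every such polarized fourfold of Picard rank one is Debarre–Voisin.

Let $(S,h)$ be a *general* K3 surface of genus 16, and let $2\delta$ be the class of the Hilbert–Chow divisor of $S^{[2]}$. Oberdieck [Ob] proved by Gromov–Witten theory that $(S^{[2]},2h-7\delta)$ is Debarre–Voisin. Using this and work of Han [Ha], Meng [Me, Theorems 1.5 and 6.4] constructed a trivector $t_1$. He proved that the canonical map $S^{[2]}\to \mathrm{Gr}(6,10)$ of [DHOV], built from Mukai's rank two bundle, is an isomorphism onto $X_{t_1}$. The open set of surfaces for which this holds is not identified there.

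### New results

**Theorem 1.** *Let $S$ be any K3 surface with an ample class $h$ of square 30.*

*(a) The pair $(S^{[2]},2h-7\delta)$ is Debarre–Voisin if and only if no $D\in\operatorname{Pic}S$ has $(D^2,D\cdot h)$ in the following table.*

| $D^2$ | $-2$ | $0$ | $2$ | $4$ | $6$ |
|---|---|---|---|---|---|
| $D\cdot h$ | $1,2,3$ | $1,\dots,7$ | $8,9,10$ | $11,12,13$ | $14$ |

*(b) Assume this condition. A slope-stable rank two bundle $F$ with $c_1=h$ and $c_2=9$ exists if and only if no class has $(D^2,D\cdot h)=(6,15)$. Whenever $F$ exists, the following hold.*

- *The space $V_S=\ker\big(\mathrm{Sym}^2H^0(F)\to H^0(\mathrm{Sym}^2F)\big)$ has dimension 10.*
- *For all $x\ne y$ in $S$, the space $U_{x,y}=\ker(V_S\to F_x\otimes F_y)$ has dimension 6.*
- *The trivectors on $V_S$ that vanish on all the $U_{x,y}$ form a line $\mathbb Ct$.*
- *The map $\{x,y\}\mapsto U_{x,y}$ extends to an isomorphism $S^{[2]}\to X_t$.*

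Thus the canonical isomorphism holds whenever $F$ exists and the pair is Debarre–Voisin at all. In particular it holds for every $S$ of Picard rank one. For general $S$, uniqueness gives $\mathbb Ct=\mathbb Ct_1$. For special $S$ we define $t$ by the linear conditions above, and make no claim about the syzygy construction of $t_1$.

Theorem 1 rests on the following analogue of the theorem of Laza [La] and Looijenga [Lo] for cubic fourfolds.

**Theorem 2.** *The set of periods of smooth Debarre–Voisin fourfolds is exactly $\mathcal P\setminus\mathcal Z$, where*
$$\mathcal Z=\mathcal D_2\cup\mathcal D_6\cup\mathcal D_8\cup\mathcal D_{10}\cup\mathcal D_{18}\cup\mathcal D_{22}.$$
*In particular, every HLS divisor is a Heegner divisor.*

The canonical model also exists in genera $24,34,46,\dots$

**Theorem 3.** *Let $m\ge3$, and let $S$ be any K3 surface of genus $m^2+m+4$ with $\operatorname{Pic}S=\mathbb Zh$. Then $(S^{[2]},2h-(2m+1)\delta)$ is Debarre–Voisin. The explicit rank four bundle $\mathcal E$ of §5 has $h^0(\mathcal E)=10$ and is globally generated. It maps $S^{[2]}$ isomorphically onto $X_t\subset \mathrm{Gr}(6,H^0(\mathcal E))$, for a trivector $t$ that is unique up to scalar.*

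Along the way we prove the following, which O'Grady [OG] proved for general $\sigma$.

**Theorem 4.** *The tautological quotient bundle is slope-stable on every smooth Debarre–Voisin fourfold.*

The proofs use neither Gromov–Witten theory nor the computer calculations of [Ha].

## 2. Notation and quoted results

Let $X$ be of $K3^{[2]}$-type, and let $H\in\operatorname{Pic}X$ have square 22 and divisibility 2. Then
$$L=H^\perp\cong II_{2,18}\oplus B(-1),\qquad B=\begin{pmatrix}2&1\\1&6\end{pmatrix},\qquad L^\vee/L\cong\mathbb Z/11 .$$
The space $\mathcal P$ is the quotient of the type IV domain of $L$ by $\Gamma=\widetilde O^+(L)$. It is normal, $\mathbb Q$-factorial and quasi-projective.

The divisor $\mathcal D_{2e}$ is the image of the hyperplanes $v^\perp$, where $v$ is primitive in $L^\vee$ and $v^2=-2e/11$. It is nonempty exactly when $e>0$ is a square modulo 11, and it is then irreducible [DM, §4]. So $\mathcal Z$ is the union of the $\mathcal D_{2e}$ with $e\le11$.

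For $x\in\operatorname{Pic}X$ define the integers
$$a(x)=\tfrac12q(x,H),\qquad e(x)=a(x)^2-\tfrac{11}2q(x).$$
The orthogonal projection of $x$ to $L^\vee$ has square $-2e(x)/11$. Hence $e(kx+jH)=k^2e(x)$. The projection $H^2(X,\mathbb Z)\to L^\vee$ is onto, because $L\oplus\mathbb ZH$ has index 11 in $H^2(X,\mathbb Z)$. Therefore the period of $(X,H)$ lies outside $\mathcal Z$ if and only if
$$e(x)\ge12\quad\text{for all }x\in\operatorname{Pic}X\setminus\mathbb ZH.\tag{1}$$

We use the following known results.

**(F1)** [DV], [BS]. The scheme $X_\sigma$ is smooth of dimension 4 exactly when $\mathrm{Disc}(\sigma)\neq0$, where $\mathrm{Disc}$ is an irreducible $SL(V)$-invariant polynomial of degree 640. At a general zero $\sigma$ of $\mathrm{Disc}$, the scheme $X_\sigma$ is a fourfold, smooth outside a surface. The period map extends to such $\sigma$, with value in $\mathcal D_{22}$.

**(F2)** Put $\mathbb P^\circ=\mathbb P(\wedge^3V^\vee)\setminus\{\mathrm{Disc}=0\}$ and $\mathcal M=\mathbb P^\circ/\!/SL(V)$. The period map $\mathcal M\to\mathcal P$ is an open immersion [OG, Theorem 1.8], [So, §6]. A pair $(X,H)$ with $H$ ample is determined by its period [Ma1, Theorem 1.10].

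**(F3)** The space $\operatorname{Pic}(\mathcal P)_{\mathbb Q}$ is spanned by Heegner divisors [BLMM]. Let $Z(n,\mu)$ be the divisor defined by the vectors $v\in\mu+L$ with $v^2=-2n$, and let $\lambda$ be the suitably normalized Hodge class. Then
$$\Theta(\tau)=-\lambda\,\mathfrak e_0+\sum_{\mu\in L^\vee/L}\ \sum_{n>0}Z(n,\mu)\exp(2\pi in\tau)\,\mathfrak e_\mu$$
is a holomorphic modular form of weight 11 with coefficients in $\operatorname{Pic}(\mathcal P)_{\mathbb Q}$ [Bo], [Mc]. It transforms by a Weil representation of $SL_2(\mathbb Z)$, which has finite image.

**(F4)** [BKPS], [GHS, §8]. Suppose that $L\subset II_{2,26}$ is primitive and that $L^\perp$ contains $2N$ roots. The quasi-pullback of the Borcherds form $\Phi_{12}$ is a nonzero holomorphic modular form for $\Gamma$, of weight $12+N$ and character $\det$. It vanishes exactly on the hyperplanes orthogonal to the roots of $II_{2,26}$ that are not in $L^\perp$.

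**(F5)** Let $X$ be projective of $K3^{[2]}$-type. Call a class *mobile* if its linear system is nonempty and has no fixed component.

1. The ample cone is one of the chambers cut out in the positive cone by the hyperplanes $x^\perp$, where $x\in\operatorname{Pic}X$ has square $-2$, or square $-10$ and divisibility 2. See [DM, §5].
2. Distinct prime divisors have nonnegative $q$-product. A prime divisor of negative square is an integral multiple of a class of square $-2$ [Ma2].
3. A nonzero mobile class $c$ is nef on some birational hyperkähler model [MZ]. If $q(c)>0$, vanishing and Riemann–Roch give $h^0(c)=\binom{q(c)/2+3}{2}$. If $q(c)=0$, then $c$ defines a Lagrangian fibration of that model over $\mathbb P^2$ [Mat]. In that case $h^0(c)\le\binom{j+2}2$ when $c$ is $j$ times a primitive class.

**(F6)** [OG, Corollary 1.7 and Lemma 8.1]. Let $H$ be ample. Consider $H$-slope-stable bundles of rank 4 with $c_1=H$ and $\mathrm{ch}_2=(H^2-c_2(X))/8$. If one of them has $H^2(\mathcal End_0)=0$, then all of them are isomorphic. The tautological quotient bundle of a smooth $X_\sigma$ has these Chern classes.

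## 3. Proof of Theorem 2

Steps 1 and 2 show that the image avoids $\mathcal Z$. This also follows from [Ob], [DM] and (F2). We give a direct proof, modelled on the use of quasi-pullbacks for K3 surfaces and cubic fourfolds. Steps 3 and 4 prove the converse. The count of boundary divisors in Step 4 reverses a familiar way of computing Picard groups from projective models, as in [GLT].

**Step 1. There is a modular form $\Psi$ of weight 32 that vanishes on $\mathcal Z$.**

In the standard coordinates of $E_8$, the vectors $b_1=\epsilon_1-\epsilon_2$ and $b_2=2\epsilon_1+\epsilon_2+\epsilon_3$ span a primitive copy of $B$. This gives a primitive embedding
$$L\subset II_{2,18}\oplus E_8(-1)=II_{2,26}.$$
The roots orthogonal to $B$ are the 40 roots $\pm\epsilon_i\pm\epsilon_j$ with $4\le i<j\le8$. So the quasi-pullback $\Psi$ has weight 32.

Let $r$ be a root of $E_8$ with $(r\cdot b_1,r\cdot b_2)=(x,y)$. Its projection $r_L\in L^\vee$ has square $-2e/11$, where $e=3x^2-xy+y^2$. The roots
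$$\epsilon_3+\epsilon_4,\qquad\epsilon_2-\epsilon_3,\qquad\tfrac12\textstyle\sum\epsilon_i,\qquad\epsilon_2+\epsilon_4,\qquad\epsilon_1+\epsilon_2$$
give $e=1,3,4,5,9$.

An element of $L^\vee/L$ is determined up to sign by its square modulo $2\mathbb Z$. So if $v\in L^\vee$ has the same square as $r_L$, one of $\pm v+(r-r_L)$ is a root of $II_{2,26}$. A vector of $L^\vee$ of square $-2$ lies in $L$ and is itself a root. By (F4), $\Psi$ vanishes on $\mathcal Z$.

**Step 2. The form $\Psi^2$ pulls back to the discriminant.**

Let $\mathcal U$ be the tautological subbundle on $\mathrm{Gr}(6,V)$. Fix an isomorphism between $\det(\wedge^3\mathcal U^\vee)$ and the anticanonical bundle. When $\mathrm{Disc}(\sigma)\ne0$, adjunction gives a holomorphic volume form $\Omega_\sigma$ on $X_\sigma$. Since $\wedge^3\mathcal U^\vee$ has rank 20, we have $\Omega_{s\sigma}=s^{-20}\Omega_\sigma$.

Write $\Omega_\sigma=\omega_\sigma^2$ with $\omega_\sigma$ a symplectic form. Its class is a point of the affine cone over the period domain, well defined up to $\pm\Gamma$. On this cone $\Psi^2$ is $\Gamma$-invariant and homogeneous of degree $-64$. Hence
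$$P(\sigma)=\Psi^2(\omega_\sigma)$$
is a holomorphic function on $\{\mathrm{Disc}\ne0\}$, homogeneous of degree 640. It is not identically zero, because the period map is dominant.

Let $\sigma$ tend to a general zero $\sigma_0$ of $\mathrm{Disc}$. Near a smooth point of $X_{\sigma_0}$, the forms $\Omega_\sigma$ converge to a nonzero form. So
$$\int\Omega_\sigma\wedge\overline\Omega_\sigma=2q(\omega_\sigma,\bar\omega_\sigma)^2$$
is bounded away from zero. The function $|\Psi^2(\omega)|\,q(\omega,\bar\omega)^{32}$ descends to a continuous function on $\mathcal P$ that vanishes on $\mathcal D_{22}$. By (F1), $P(\sigma)\to0$.

By the extension theorems of Riemann and Hartogs, $P$ extends to a polynomial of degree 640 divisible by $\mathrm{Disc}$. Thus $P$ is a nonzero constant multiple of $\mathrm{Disc}$. In particular $\mathcal M\cap\mathcal Z=\emptyset$.

**Step 3. We have $\dim\operatorname{Pic}(\mathcal P)_{\mathbb Q}\le6$.**

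Let $\phi$ be a linear form on $\operatorname{Pic}(\mathcal P)_{\mathbb Q}$ that kills the six classes $\lambda,\mathcal D_2,\mathcal D_6,\mathcal D_8,\mathcal D_{10},\mathcal D_{18}$. Then all Fourier coefficients of $\phi(\Theta)$ of exponent $n<1$ vanish.

Divide $\phi(\Theta)$ by the cusp form $\eta^{24}$, which has weight 12 and no zeros in the upper half plane. The quotient has weight $-1$ and is holomorphic, including at the cusp. It is therefore zero. So $\phi$ kills every $Z(n,\mu)$, and by induction on $e$ it kills every $\mathcal D_{2e}$. By (F3), $\phi=0$.

**Step 4. Counting boundary components.**

The variety $\mathbb P^\circ$ is affine, so $\mathcal M$ is affine. The complement of a dense affine open subset of a separated variety has pure codimension one (EGA IV, 21.12.7). So $\mathcal P\setminus\mathcal M$ is a union of distinct prime divisors $Z_1,\dots,Z_b$.

Suppose that $\sum n_iZ_i=\operatorname{div}(g)$. Then $g$ is a unit on $\mathcal M$, and it pulls back to a unit on $\mathbb P^\circ$. Every unit on the complement of an irreducible projective hypersurface is constant. Hence all $n_i$ are zero.

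The $Z_i$ are thus linearly independent in $\operatorname{Cl}(\mathcal P)_{\mathbb Q}=\operatorname{Pic}(\mathcal P)_{\mathbb Q}$, and $b\le6$ by Step 3. By Step 2, the six components of $\mathcal Z$ are among them. Therefore $\mathcal P\setminus\mathcal M=\mathcal Z$. ∎

By (F2), Theorem 2 can be restated as follows.

**Corollary 3.1.** *The pair $(X,H)$ is Debarre–Voisin if and only if $H$ is ample and (1) holds.*

## 4. The quotient bundle

In this section $X=X_\sigma$ is any smooth Debarre–Voisin fourfold. We write
$$0\to\mathcal U\to V\otimes\mathcal O\to\mathcal Q\to0$$
for the tautological sequence, both on the Grassmannian and on $X$.

The next lemma is a Koszul computation of the kind used in [DV] and [Me]. We give a proof by hand.

**Lemma 4.1.**

*(a) $H^0(X,\mathcal Q)=V$, and $H^i(X,\mathcal Q)=0$ for $i>0$.*

*(b) The map $\wedge^3V\to H^0(X,\wedge^3\mathcal Q)$ is injective.*

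*(c) Every trivector that vanishes on all $\mathcal U_x$, $x\in X$, is a multiple of $\sigma$.*

*Proof.* The bundles $N_j=\wedge^j(\wedge^3\mathcal U)$, $1\le j\le20$, resolve the ideal of $X$. It suffices to prove the following on the Grassmannian, for all $j\geq1$.

- For (a): $H^*(N_j\otimes\mathcal Q)=0$.
- For (b): $H^{j-1}(N_j\otimes\wedge^3\mathcal Q)=0$.
- For (c): $H^{j-1}(N_j\otimes\wedge^3\mathcal U^\vee)$ is $\mathbb C$ for $j=1$ and zero otherwise.

Let $S_\lambda\mathcal U$ be an irreducible summand of $N_j\otimes\wedge^u\mathcal U^\vee$, where $u\in\{0,3\}$. Put
$$k=\#\{i:\lambda_i\ge i\},\qquad s=\lambda_1+\dots+\lambda_k.$$
Bott's algorithm for $S_\lambda\mathcal U\otimes\wedge^p\mathcal Q$ uses the four numbers in $\{10,\dots,6\}\setminus\{10-p\}$, followed by the six numbers $\lambda_i+6-i$. So cohomology can occur only in two cases:

- (I) $k=0$ or $\lambda_k\ge k+5$. It is then in degree $4k$.
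- (II) $k\ge1$, $\lambda_k=k+4-p$, and $\lambda_i\ge k+4$ for $i<k$. It is then in degree $4k-p$.

A weight of $N_j$ is a sum of indicator vectors of $j$ distinct 3-subsets of $\{1,\dots,6\}$. Counting their intersections with $\{1,\dots,k\}$ gives $s\le b_k(j)$, with $b_k$ as in the table below. Since $\lambda_i\le k$ for $i>k$, we also have
$$s\ge3j-u-k(6-k).\tag{2}$$
Together these inequalities bound $j$.

| $k$ | 1 | 2 | 3 | 4 | 5 | 6 |
|---|---|---|---|---|---|---|
| $b_k(j)$ | $j$ | $j+4$ | $\min(2j+1,j+11)$ | $2j+4$ | $2j+10$ | $3j$ |
| bound on $j$ if $u=0$ | 2 | 6 | 10 | 12 | 15 | 20 |
| bound on $j$ if $u=3$ | 4 | 7 | 11 | 15 | 18 | 20 |

If $u=0$, then $k\ge1$. If moreover $(k,j)=(3,10)$, then $s=21$, which forces $\lambda=(7,7,7,3,3,3)$.

(a) Here $u=0$ and $p=1$. Both cases require $s\ge k(k+4)-1$. The table leaves only $(k,j)=(3,10)$, and $(k,j)=(6,20)$ with $\lambda=(10^6)$. In both, $\lambda_k=k+4$, which fits neither (I) nor (II).

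(b) Here $u=0$ and $p=3$. Case (I) needs $j=4k+1$, which the table excludes. Case (II) needs $j=4k-2$ and $\lambda_k=k+1$, so $k\le3$.

- If $k=1$, then $\lambda=(2,1^4)$. But $\wedge^2\wedge^3=S_{(2,2,1,1)}\oplus S_{(1^6)}$.
- If $k=2$, then (2) gives $\lambda_1\ge7>j$, which is impossible.
- If $k=3$, then $\lambda_3=7\ne4$.

(c) Here $u=3$ and $p=0$. We need $j=4k+1$, so $k=0$ and $j=1$. Then $\lambda=0$, which occurs once in $\mathcal End(\wedge^3\mathcal U)$. ∎

We record two consequences.

- **(Q1)** A nonzero torsion-free quotient $A$ of $\mathcal Q$ has nonzero mobile first Chern class. It is mobile because $A$ is globally generated. If it were zero, $A$ would be trivial, contradicting $H^0(\mathcal Q^\vee)=H^4(\mathcal Q)^\vee=0$.
- **(Q2)** If $A$ has rank 2, the image of $V$ in $H^0(A)$ has dimension at least 8. Indeed, by (b) the rank two kernel cannot have three independent sections.

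**Lemma 4.2.** *Let $\mathcal O(\ell)\to\mathcal Q$ be a nonzero map. Then $h^0(H-3\ell)\ge1$ or $h^0(H-2\ell)\ge2$.*

*Proof.* Contraction with $\sigma$ gives a map $\mathcal Q\to\wedge^2\mathcal U^\vee$ on $X$. Let $\beta:\mathcal O(\ell)\to\wedge^2\mathcal U^\vee$ be the composite, and consider the generic rank of this skew form.

If the rank is 6, the Pfaffian is a nonzero section of $H-3\ell$.

If the rank is 4, then $\beta\wedge\beta$ is a nonzero section of
$$\wedge^2\mathcal U(H-2\ell)\subset\wedge^2V\otimes\mathcal O(H-2\ell).$$
If $h^0(H-2\ell)=1$, this section is a constant bivector times a section of $H-2\ell$. Some nonzero vector then lies in every $\mathcal U_x$, contradicting Lemma 4.1(a).

Finally, suppose that the rank is at most 2. For general $x\in X$, let $V_7\supset\mathcal U_x$ be the preimage of $\mathcal O(\ell)_x\subset\mathcal Q_x$. Then $\sigma|_{V_7}=z\wedge y_1\wedge y_2$, where $\ker z=\mathcal U_x$, the form $y_1$ is independent of $z$, and $y_2$ may be zero. The hyperplanes $\ker(z+sy_1)$ sweep out a line in $X$ through $x$. This is impossible, because $X$ is not uniruled. ∎

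**Proof of Theorem 4.** Slopes are proportional to $a(c_1)/\mathrm{rank}$, and $a(H)=11$. We must show that torsion-free quotients of $\mathcal Q$ of rank $1,2,3$ satisfy, respectively,
$$a(c_1)\ge3,\ 6,\ 9.\tag{3}$$

We use two numerical facts. First, (1) holds by Theorem 2, so every nonzero mobile class has $a\ge4$. Second, by (F5.2), every effective class $N$ has $q(N)\ge-2a(N)^2$, and hence $e(N)\le12a(N)^2$.

*Rank 1.* This follows from (Q1) and the first fact.

*Rank 2.* Let $A$ be the quotient, $c=c_1(A)$, and $W$ the image of $V$ in $H^0(A)$. Fix a nonzero $w\in W$, and let $W_1\subsetneq W$ consist of the sections generically proportional to $w$. The wedge product $W_1\times W/W_1\to H^0(c)$ has no zero divisors. Hopf's lemma and (Q2) give
$$h^0(c)\ge\dim W-1\ge7.$$
Suppose that $a(c)\le5$. Then (1) gives $q(c)\le2$. By (F5.3), $q(c)=0$ and $c$ is divisible by some $j\ge3$. Then $25\ge e(c)\ge9\cdot12$, a contradiction.

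*Rank 3.* The kernel is a line bundle $\mathcal O(\ell)$. Suppose that $a(\ell)\ge3$, and apply Lemma 4.2.

If $H-3\ell$ is effective, then $a(\ell)=3$ and $a(H-3\ell)=2$. So $9e(\ell)=e(H-3\ell)\le48$, contradicting (1).

Otherwise $H-2\ell=c+N$, with $c$ nonzero and mobile, and $N$ effective or zero. Since $a(c)\ge4$, we get $a(\ell)=3$ and $a(N)\le1$. Hence $q(H-2\ell)\ge q(N)\ge-2$. So $4e(\ell)=e(H-2\ell)\le25+11$, again contradicting (1). ∎

## 5. Bundles on Hilbert squares

Let $S$ be a K3 surface with an ample class $h$ of square $2(m^2+m+3)$. We have $\operatorname{Pic}S^{[2]}=\operatorname{Pic}S\oplus\mathbb Z\delta$, with $q(\delta)=-2$. The class
$$H=2h-(2m+1)\delta$$
has square 22 and divisibility 2. Suppose that $F$ is a slope-stable rank two bundle on $S$, with $c_1(F)=h$ and Mukai vector of square $-2$.

Let $Y$ be the blow-up of $S\times S$ along the diagonal $\Delta$, with exceptional divisor $\Xi$. Let $\rho:Y\to S^{[2]}$ be the double cover, so that $\rho^*\delta=\Xi$. Let $T$ be the pullback of $F\boxtimes F$ to $Y$.

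The swap splits $\rho_*T$ into eigenbundles $F^+$ and $F^-$ of rank 4. By [OG, §5], they have $H^*(\mathcal End_0)=0$ and discriminant $c_2(S^{[2]})$, and
$$c_1(F^+)=2h-\delta,\qquad c_1(F^-)=2h-3\delta.$$
Define
$$\mathcal E=\begin{cases}F^+(-\tfrac m2\delta)&\text{if $m$ is even,}\\[2pt]F^-(-\tfrac{m-1}2\delta)&\text{if $m$ is odd.}\end{cases}$$
Then $\mathcal E$ has the Chern classes in (F6). For $m=3$ it is the bundle of [DHOV], by [Me, Proposition 6.1].

Away from $\Xi$ we have $\rho^*\mathcal E=F\boxtimes F$, and sections of bundles on $S\times S\setminus\Delta$ extend over $\Delta$. This has two consequences, for $C\in\operatorname{Pic}S$ and $n\in\mathbb Z$. First,
$$h^0(S^{[2]},C-n\delta)\le h^0(S,C)^2.\tag{4}$$
Second, a nonzero map $\mathcal O(C-n\delta)\to\wedge^r\mathcal E$ gives a nonzero section
$$s\in H^0\big(S\times S,\ \wedge^r(F\boxtimes F)\otimes(\mathcal O(-C)\boxtimes\mathcal O(-C))\big).\tag{5}$$
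Then $F^{\otimes r}(-C)$ has a nonzero section. Since $F^{\otimes r}$ is semistable,
$$C\cdot h\le rh^2/2.\tag{6}$$

The idea of comparing $\mathcal E$ with $\mathcal Q$ through (F6) comes from [Ha] and [Me]. We do not know in advance that $\mathcal E$ is $H$-stable, so we first obtain only a nonzero map.

**Proposition 5.1.** *Suppose that $(S^{[2]},H)\cong(X_\sigma,\mathcal O(1))$. Then there is a nonzero map $f:\mathcal Q\to\mathcal E$. Let $r$ be its rank, and write $c=c_1(\operatorname{im}f)=C-n\delta$.*

*(i) If $r=4$, then $f$ is an isomorphism.*

*(ii) The class $c$ is nonzero and mobile, and $0<C\cdot h\le rh^2/2$.*

*(iii) If $r=2$, then $\xi=h-C$ is effective and nonzero.*

*(iv) If $r=3$, put $C'=C-h$. Then $h^0(3C'-h)\ge1$ or $h^0(2C')\ge2$.*

*Proof.* Since $H^2(\mathcal End_0\mathcal E)=0$ and $\det\mathcal E=H$, the bundle $\mathcal E$ extends to a family $\mathcal E_b$ on $X_b$, for $b$ in a small ball around $\sigma$. After shrinking the ball, $H^2(\mathcal End_0\mathcal E_b)=0$ for all $b$.

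By (6), $H^0(\wedge^k\mathcal E(-jH))=0$ for $1\le k\le3$ and $j\ge1$. By semicontinuity the same holds for $\mathcal E_b$ when $b$ is very general. For such $b$ we also have $\operatorname{Pic}X_b=\mathbb ZH$, so $\mathcal E_b$ is slope-stable. Theorem 4 and (F6) give $\mathcal E_b\cong\mathcal Q_b$. By semicontinuity, $\operatorname{Hom}(\mathcal Q,\mathcal E)\ne0$.

(i) The determinant of $f$ is a nonzero section of the trivial bundle.

(ii) The first claim is (Q1). Thus $c$ lies in the closure of the positive cone, and $C\cdot h=q(c,h)>0$. The upper bound is (6), applied to $\det(\operatorname{im}f)\to\wedge^r\mathcal E$.

(iii) We have
$$\wedge^2(F\boxtimes F)=(\mathrm{Sym}^2F\boxtimes\mathcal O(h))\oplus(\mathcal O(h)\boxtimes\mathrm{Sym}^2F).$$
After swapping the factors if necessary, (5) has a nonzero component
$$s_1\in H^0(\mathcal End_0F(\xi))\otimes H^0(\xi).\tag{7}$$
So $\xi$ is effective. It is nonzero because $F$ is simple.

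(iv) The kernel of $f$ is a line bundle of class $\ell=H-c$. Modulo $\delta$, the classes $H-3\ell$ and $H-2\ell$ are $3C'-h$ and $2C'$. Apply Lemma 4.2 and (4). ∎

**Proof of Theorem 3.** Put $\nu=m^2+m+3$ and $p=2m+1$, so that $p^2=4\nu-11$.

The class $h-\varepsilon\delta$ is ample for small $\varepsilon>0$. If $H$ is not ample, (F5.1) gives a class $jh-k\delta$ with
$$j\ge1,\qquad 2\nu j\le pk,\qquad k^2=\nu j^2+\kappa,$$
where either $\kappa=1$, or $\kappa=5$ and $j$ is even. Squaring the inequality gives $11\nu j^2\le\kappa(4\nu-11)$, which fails in both cases. So $H$ is ample.

Next, $e(jh+k\delta)=\nu(pj+2k)^2$ and $\nu\ge15$, so (1) holds. By Corollary 3.1, $(S^{[2]},H)$ is Debarre–Voisin.

A semistable sheaf $F$ with Mukai vector $(2,h,(\nu+1)/2)$ exists [Hu, Chapter 10]. It is slope-stable because $\operatorname{Pic}S=\mathbb Zh$. It is locally free because its Mukai vector has square $-2$.

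Now apply Proposition 5.1. Part (ii) excludes $r=1$, and it forces $C=h$ if $r$ is 2 or 3. This contradicts (iii) and (iv), respectively. Hence $\mathcal E\cong\mathcal Q$. The remaining claims follow from Lemma 4.1(a) and (c). ∎

## 6. Genus 16

From now on $h^2=30$ and $H=2h-7\delta$, so $a(D-k\delta)=D\cdot h-7k$. The *degree* of $D\in\operatorname{Pic}S$ is $D\cdot h$, and its *type* is $(D^2,D\cdot h)$.

### Proof of Theorem 1(a)

*Necessity.* A class of type $(-2,d)$ with $1\le d\le3$ is effective, and has a smooth rational component $R$ of degree at most 3. A line in $R^{(2)}\cong\mathbb P^2$ has $H$-degree $2R\cdot h-7<0$. So $H$ is not ample.

For the other types, the following classes violate (1).

| type of $D$ | $x$ | $e(x)$ |
|---|---|---|
| $(0,1),\dots,(0,6)$ | $h-D-3\delta$ | $9,5,3,3,5,9$ |
| $(0,7),(2,8),(2,9),(2,10)$ | $D-\delta$ | $11,1,4,9$ |
| $(4,11),(4,12),(4,13),(6,14)$ | $h-D-2\delta$ | $3,5,9,4$ |

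*Sufficiency.* Assume that no listed type occurs. We check the two conditions of Corollary 3.1.

For $x=D+k\delta$, put $d=D\cdot h$ and $\theta=d^2-30D^2\ge0$. Then
$$60\,e(x)=(60k+7d)^2+11\theta.$$
If $\theta=0$, then $D=jh$ and $e(x)=15(2k+7j)^2$. This is at least 15 unless $x\in\mathbb ZH$.

Suppose that $\theta>0$ and $e(x)\le11$. Then $\theta\le60$. Some class $\pm D+jh$ has degree between 0 and 15, and it has the same $\theta$. The condition $0<\theta\le60$ determines its square from its degree. Its type is $(-2,0)$, a listed type, or $(6,15)$. The first contradicts the ampleness of $h$. In the last case $\theta=45$ and $d\equiv15\pmod{30}$, so $60e(x)\ge225+495$ and $e(x)\ge12$. This proves (1).

Suppose that $H$ is not ample. By (F5.1), some wall class $x=D-k\delta$ with $k\ge0$ is orthogonal to $h-u\delta$, where $0<u\le7/2$. Since $h$ is ample, $k\ne0$. So $0<D\cdot h\le7k$.

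- If $q(x)=-2$, then $D^2=2k^2-2$. The Hodge index theorem leaves only $k=1$, with type $(0,d)$ and $d\le7$, and $k=2$, with type $(6,14)$.
- If $q(x)=-10$ and $x$ has divisibility 2, then $k$ is odd and $D=2D'$, with $D'^2=(k^2-5)/2$. The Hodge index theorem leaves only $k=1$ and $k=3$. Then $D'$ has type $(-2,d)$ with $d\le3$, or type $(2,d)$ with $8\le d\le10$.

All these types are listed, so $H$ is ample. ∎

### Proof of Theorem 1(b)

**Existence of $F$.** If $D$ has type $(6,15)$, any bundle $F$ with the given Chern classes has $\chi(F(-D))=1$. So $F(-D)$ or its dual $F(D-h)$ has a section, and $F$ is not slope-stable.

Conversely, a semistable sheaf with Mukai vector $(2,h,8)$ always exists [Hu, Chapter 10]. If it is not slope-stable, it has a saturated rank one subsheaf whose class $D$ has degree 15. Then $9=c_2\ge15-D^2$, and the Hodge index theorem gives $D^2=6$. If it is slope-stable, it is locally free and unique, because its Mukai vector has square $-2$.

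Assume from now on that neither a listed type nor $(6,15)$ occurs. We show that the map $f$ of Proposition 5.1 has rank 4.

**Lemma 6.1.**

*(a) Every curve on $S$ has degree at least 4.*

*(b) If $D\cdot h>0$ and $D^2\ge0,2,4,6,8$, then $D\cdot h\ge8,11,14,16,18$, respectively.*

*(c) If $h^0(D)\ge2,3,4,5,6$, then the mobile part of $D$ has degree at least $8,11,14,16,18$, respectively.*

*Proof.* Part (b) follows from the Hodge index theorem and our assumption. For $D^2=8$, note that if $D$ has degree 16 or 17, then $h-D$ has type $(6,14)$ or $(4,13)$. Part (a) follows from (b) and the assumption on $(-2)$-classes.

For (c), a nonzero mobile system $|M|$ on a K3 surface is base-point-free [Hu, Chapter 2]. Either $M^2>0$ and $h^0(M)=M^2/2+2$, or $M$ is $j$ times an elliptic pencil and $h^0(M)=j+1$. Apply (b). ∎

For $C\in\operatorname{Pic}S$, put $W_C=H^0(F(-C))$.

**Lemma 6.2.**

*(a) If $C\cdot h\ge14$, then $W_C=0$.*

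*(b) If $C\cdot h\ge7$, then no nonzero element of $W_C\otimes W_C$ vanishes along $\Delta$.*

*Proof.* (a) Suppose that $F(-C)$ has a nonzero section. By stability, $C\cdot h=14$ and the section has isolated zeros. So $0\le c_2(F(-C))=C^2-5$. This contradicts Lemma 6.1(b).

(b) No two independent elements of $W_C$ are generically proportional. Otherwise, by Lemma 6.1(c), $F$ would contain a line bundle of degree at least $7+8=15$. So the kernel of $\wedge^2W_C\to H^0(h-2C)$ contains no nonzero decomposable element. Comparing with the dimension of $\mathrm{Gr}(2,W_C)$ gives
$$h^0(h-2C)\ge2\dim W_C-3.$$

Suppose that $\dim W_C\ge4$. By Lemma 6.1, $C\cdot h=7$, and $h-2C$ is mobile of square 6. This gives $C^2=1$, which is impossible. So $\dim W_C\le3$.

If $\dim W_C\le2$, evaluation at a general point is injective, and the claim follows. If $\dim W_C=3$, the kernel of evaluation at a general point $x$ is a line $\kappa_x\subset W_C$ that varies with $x$. It suffices to treat skew and symmetric tensors separately.

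A nonzero skew tensor is decomposable, so it does not vanish on $\Delta$. A symmetric tensor that vanishes on $\Delta$ is a quadratic form divisible by every $\kappa_x$, so it is zero. ∎

Let $z$ be an anti-invariant local equation of $\Xi$. A local frame of $F$ gives a frame $\alpha,\beta_1,\beta_2,\beta_3$ of $T$, with $\alpha$ skew and the $\beta_i$ symmetric. The bundle $\mathcal E=F^-(-\delta)$ has local frame $z\alpha,\,z^2\beta_1,\,z^2\beta_2,\,z^2\beta_3$.

Thus $\mathcal E$ is the sheaf of invariant sections of $T$ that vanish on $\Xi$, and $H^0(\mathcal E)=V_S$. Moreover $\wedge^r\rho^*\mathcal E\subset(\wedge^rT)(-(2r-1)\Xi)$. Hence
$$\text{the section (5) vanishes to order at least }2r-1-n\text{ along }\Delta.\tag{8}$$

**Lemma 6.3.** *If $c$ is a nonzero mobile class on $S^{[2]}$, then $\operatorname{Hom}(\mathcal O(c),\mathcal E)=0$.*

*Proof.* Write $c=C-n\delta$, and suppose that there is a nonzero map. We have $C^2\ge2n^2$ and $C\cdot h>0$, so $C\cdot h\ge8$. The section (5) is a nonzero element of $W_C\otimes W_C$. Lemma 6.2 and (8) give $C\cdot h\le13$ and $n\ge1$. By Lemma 6.1(b), $C^2=2$, $n=1$ and $11\le C\cdot h\le13$.

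Now $\operatorname{Hom}(\mathcal O(C-\delta),\mathcal E)=\wedge^2W_C$, so $\dim W_C\ge2$. As in the proof of Lemma 6.2, $h-2C$ is then effective. Its degree is at most 8, so it has at most two components, counted with multiplicity. Its square is therefore $-8$ or at least $-4$. But its square is $38-4C\cdot h\in\{-6,-10,-14\}$, a contradiction. ∎

We now exclude the ranks $r\le3$, in the notation of Proposition 5.1.

**Rank 1.** This contradicts Lemma 6.3.

**Rank 2.** By (Q2), $\operatorname{im}f$ has 8 independent sections. By Lemma 6.3, no two independent sections of $\mathcal E$ are generically proportional. As above, this gives
$$h^0(c)\ge2\cdot8-3=13.$$
The class $\xi=h-C$ is effective and nonzero, so $C\cdot h\le26$.

If $q(c)=0$, then (F5.3) shows that $c$ is divisible by some $j\ge4$. Lemma 6.1(b) then gives $C\cdot h\ge32$, which is impossible. So $q(c)>0$, and (F5.3) gives $q(c)\ge6$. That is,
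$$C^2\ge2n^2+6.$$
By (3), $30-\xi\cdot h-7n\ge6$, so $n\le2$. By (8), the section $s_1$ in (7) vanishes to order at least $3-n$ along $\Delta$.

- *Case $n=2$.* Here $\xi\cdot h\le10$. Since $s_1$ vanishes on $\Delta$, we have $h^0(\xi)\ge2$. By Lemma 6.1, $\xi$ is an elliptic pencil. By the base-point-free pencil trick, the tensors in (7) that vanish on $\Delta$ form the space $H^0(\mathcal End_0F)=0$. This is a contradiction.

- *Case $n=1$.* Here $C^2\ge8$, so $\xi\cdot h\le12$. Restricting $s_1$ to $\{x\}\times S$, for general $x$, gives a member of $|\xi|$ that is singular at $x$. But the mobile part of $\xi$ is zero, an elliptic pencil, or of square 2. In each case it maps $S$ onto a projective space, so no member is singular at a general point.

- *Case $n\le0$.* Here $C^2\ge6$, so $\xi\cdot h\le14$. For general $x$, some member of $|\xi|$ has multiplicity at least 3 at $x$. The only possibility not covered by the previous case is that the mobile part has square 4. It then maps $S$ onto a nondegenerate surface in $\mathbb P^3$. Such a surface has nonzero second fundamental form at a general point, so no plane section has multiplicity at least 3 there.

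**Rank 3.** Put $C'=C-h$. We first show that $C'\cdot h\ge7$. This is clear if $3C'-h$ is effective. Otherwise $h^0(2C')\ge2$, by Proposition 5.1(iv).

Suppose that $C'\cdot h\le6$. By Lemma 6.1, the fixed part of $2C'$ has degree at most 4, so it is zero or an integral curve. Hence $(2C')^2\ge-2$, and so $C'^2\ge0$. This contradicts Lemma 6.1(b).

Since $\wedge^3(F\boxtimes F)=F(h)\boxtimes F(h)$, the section (5) is a nonzero element of $W_{C'}\otimes W_{C'}$. Lemma 6.2(a) gives $C'\cdot h\le13$. By (3), $30+C'\cdot h-7n\ge9$, so $n\le4$. By (8), the section vanishes along $\Delta$. This contradicts Lemma 6.2(b).

Thus $f:\mathcal Q\to\mathcal E$ is an isomorphism. By Lemma 4.1(a), it identifies $V$ with $H^0(\mathcal E)=V_S$. It also identifies the embedding $X_\sigma\subset \mathrm{Gr}(6,V)$ with the map defined by $\mathcal E$. The fibre of $\mathcal E$ at a reduced subscheme $\{x,y\}$ is $F_x\otimes F_y$, so this map sends $\{x,y\}$ to $U_{x,y}$. Finally, Lemma 4.1(c) shows that the trivectors vanishing on all $U_{x,y}$ are the multiples of $t=\sigma$. ∎
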